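\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fq}{\mathfrak{q}}
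\newcommand{\sbar}{{\overline{\sigma}}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\hch}{\widehat{\operatorname{ch}}}
\newcommand{\hdeg}{\widehat{\deg}\,}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\hF}{h_{\mathrm{Fal}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{On the Colmez conjecture in families for non-abelian CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Barquero-Sanchez and Masri proved the Colmez conjecture for infinitely many non-abelian CM extensions $E$ of a given
totally real field, with prescribed ramification. Maillot and R\"ossler have conjectured an extension of Colmez's formula to abelian schemes over a base of
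dimension $d$, in which Artin $L$--functions are differentiated at $s=-d$. We prove the numerical form of their conjecture, modulo rational multiples of
logarithms of primes, for every CM field, every projective base of dimension $d\geq 1$, and every embedding of signature $(m,1)$ or $(m,0)$.
Here $m$ and the other signatures are arbitrary. This extends the theorem of Barquero-Sanchez and Masri to such families.
We also remove the auxiliary hypotheses from their construction of the fields $E$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Colmez conjecture and its extension to families}
Let $F$ be a totally real field of degree $n$, let $E/F$ be a CM extension, and let $E^s$ be the Galois closure of $E$. For a function $f$ on
$\Gal(E^s/\Q)$, write $f^0$ for its average under conjugation, and put
\[
Z(f,s):=\sum_{\chi}(f,\chi)\frac{L'(\chi,s)}{L(\chi,s)} .
\]
The sum is over the irreducible characters, $(\cdot,\cdot)$ is the usual inner product, and the $L$--functions are incomplete.
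Colmez \cite{Col93} conjectured that an abelian variety $A_\Phi$ with complex multiplication by $\OO_E$ and CM type $\Phi$ has Faltings height
$-Z(f,0)$, where $f(g)=\#(\Phi\cap g\Phi)$, up to an explicit conductor term. When the Galois group permutes the CM types transitively, this reads
\begin{equation}\label{colmez}
\hF(A_\Phi)=-\frac12\frac{L'(\chi_{E/F},0)}{L(\chi_{E/F},0)}-\frac14\log\left(\frac{|d_E|}{d_F}\right)-\frac n2\log(2\pi).
\end{equation}

A CM abelian variety is the zero-dimensional case of the following notion.

\begin{definition}
Let $S$ be a smooth connected projective variety over $\Qb$. An \textit{$E$-family} over $S$ is a polarized abelian scheme $A\to S$ with a
ring homomorphism $E\to\operatorname{End}(A)\otimes\Q$ such that the Rosati involution induces complex conjugation on $E$.
\end{definition}

The bundle of invariant $1$-forms of an $E$-family splits as $\omega=\bigoplus_\sigma\omega_\sigma$, where $\sigma$ runs over $\Hom(E,\Qb)$.
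Let $r_\sigma$ be the rank of $\omega_\sigma$. We call $(r_\sigma,r_\sbar)$ the \textit{signature} at $\sigma$. The sum $r=r_\sigma+r_\sbar$ is
independent of $\sigma$, and $A$ has relative dimension $rn$. At each complex place we give $\omega$ the hermitian form which is $\pi^{-1}$ times the dual
of the Riemann form. The hermitian bundle
\[
H_\sigma:=\omega_\sigma\oplus\omega_\sbar^\vee
\]
is the graded bundle of the Hodge filtration on the $\sigma$-part of $H^1_{\mathrm{dR}}(A/S)$.

Let $d=\dim S$. A polynomial $\alpha$ of degree $d+1$ in the arithmetic Chern classes of these bundles has a normalized arithmetic degree $\la\alpha\ra\in\R$ on any
integral model (see Section \ref{prelim}). It is independent of the model modulo
\[
\cL:=\sum_{p}\Q\log p ,
\]
and the symbol $\equiv$ will denote congruence modulo $\cL$. Put $\eta_d:=1+\frac12+\dots+\frac1d$. The following is the numerical form, for projective bases, of a
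conjecture of Maillot and R\"ossler \cite{MR02,MR18}. We write it with Colmez's conventions.

\begin{conjecture}\label{MR}
Let $d\geq1$ and $f_\sigma(g):=\deg\ch_d(\omega_{g^{-1}\sigma})$. Then
\begin{equation}\label{MRformula}
\la\hch_{d+1}(H_\sigma)\ra\equiv-Z(f_\sigma,-d)-\frac{\eta_d}{2}\deg\ch_d(\omega_\sigma).
\end{equation}
\end{conjecture}

To see the link with Colmez's conjecture, take $d=0$ and $A=A_\Phi$. Then $\sum_{\sigma\in\Phi}f_\sigma(g)=\#(\Phi\cap g\Phi)$, while
$\sum_{\sigma\in\Phi}\la\hch_1(H_\sigma)\ra\equiv\hF(A_\Phi)+\frac n2\log(2\pi)$.

\subsection{Previous work}
For abelian $E$ the Colmez conjecture is due to Colmez \cite{Col93} and Obus \cite{Obu13}, and Yang \cite{Yan10} obtained the first non-abelian cases.
The average over all CM types was established in \cite{AGHM18,YZ18}. From the average, Barquero-Sanchez and Masri \cite[Theorem A]{BM16} deduced
\eqref{colmez} for infinitely many non-Galois CM extensions, with prescribed ramification, of each $F$ of degree at least $3$.
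Further cases and reductions can be found in \cite{BMT17,YY17,Zha25}.

In positive dimension, Maillot and R\"ossler \cite{MR18} treat abelian fields by means of the equivariant arithmetic Riemann--Roch theorem; for the trivial
character see also K\"ohler \cite{Koh01}. Related formulas are known for particular Shimura varieties through the theory of special cycles; see
\cite{KRY06,BBK07,BH21} and, over general totally real fields, the works of Yuan \cite{Yua22} and Guo \cite{Guo26}. Feng, Yun and Zhang \cite{FYZ26} study
a function field analogue. The closest results to ours are those of \cite{MR18}, where the base is general but the field is abelian, and those of
\cite{Yua22,Guo26}, where the field is general but the base is a Shimura variety.

\subsection{Statement of the main results}
Our first result extends \cite[Theorem A]{BM16} from CM abelian varieties to families.

\begin{thmx}\label{thmA}
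Let $F$ be a totally real field of degree $n\geq2$, and let $\mathcal R$, $\mathcal U_1$, $\mathcal U_2$ be any pairwise disjoint finite sets of prime ideals of $F$.
There is a set of prime ideals $\fq$ of $F$, of positive natural density and disjoint from these three sets, for which the following statements hold.
\begin{itemize}
\item[(i)] There is an element $\Delta_\fq\in\OO_F$ with $\Delta_\fq\OO_F=\fq\prod_{\mathfrak r\in\mathcal R}\mathfrak r$ such that $E_\fq:=F(\sqrt{\Delta_\fq})$
is a CM field which is not Galois over $\Q$.
\item[(ii)] The prime ideals ramified in $E_\fq/F$ are those dividing $\Delta_\fq$. The primes in $\mathcal U_1$ split and those in $\mathcal U_2$ are inert.
\item[(iii)] The Colmez conjecture holds for $E_\fq$, in the form \eqref{colmez}.
\item[(iv)] For every $E_\fq$-family over a base of dimension $d\geq 1$ and every $\sigma$ with $\min(r_\sigma,r_\sbar)\leq1$, formula \eqref{MRformula} holds.
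If $d$ is even, it takes the form
\begin{equation}\label{nice}
\la\hch_{d+1}(H_\sigma)\ra\equiv-\left(\frac1n\frac{L'(\chi_{E_\fq/F},-d)}{L(\chi_{E_\fq/F},-d)}+\frac{\eta_d}2\right)\deg\ch_d(\omega_\sigma).
\end{equation}
\end{itemize}
\end{thmx}

\begin{remark}
In \cite{BM16} the extensions must also ramify at an auxiliary prime $\mathfrak p$ above a completely split rational prime, and the three sets are subject to
coprimality conditions. That theorem follows from (i)--(iii) on placing $\mathfrak p$ in $\mathcal R$. These three parts need only a small change in the argument
of \cite{BM16}. The substance of Theorem \ref{thmA} is (iv).
\end{remark}

Part (iv) comes from our second result, which places no condition on the field.

\begin{thmx}\label{thmB}
Let $E$ be any CM field, and let $A\to S$ be any $E$-family with $\dim S\geq1$. Then Conjecture \ref{MR} is true for every embedding $\sigma$ with
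$\min(r_\sigma,r_\sbar)\leq1$.
\end{thmx}

The base need not be a Shimura variety, the characters in $f_\sigma$ need not be abelian or rational, and nothing is assumed at the other embeddings.

\begin{corollary}
Suppose that $r_\sigma\leq1$ for all $\sigma$ in some CM type of $E$. Then Conjecture \ref{MR} is true at every embedding. In particular, it is true for all
$E$-families of relative dimension at most $3n$.
\end{corollary}

\begin{remark}
We do not prove Conjecture \ref{MR} at embeddings with $r_\sigma,r_\sbar\geq2$; the obstacle is that \eqref{segrezero} can fail there.
Nor do we determine the element of $\cL$ in \eqref{MRformula} for a given model. Finally, the proof of Theorem \ref{thmB} requires $d\geq1$, and it does not give
the original Colmez conjecture for a general CM field.
\end{remark}

\subsection{Explicit formulas}

\begin{example}
Let $E=\Q(\sqrt{-5-2\sqrt2})$ be the non-Galois quartic field considered in \cite{BM16}. The proof of \eqref{nice} applies to it.
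Abelian sixfolds with an action of $E$ and signature $(2,1)$ at both places of $\Q(\sqrt2)$ are parametrized by quotients of a product of two complex $2$-balls.
For every smooth projective surface over $\Qb$ mapping to such a moduli space, and every $\sigma$ with $r_\sigma=1$, we get
\[
\la\hch_3(H_\sigma)\ra\equiv-\frac14\left(\frac{L'(\chi_{E/F},-2)}{L(\chi_{E/F},-2)}+\frac32\right)\deg c_1(\omega_\sigma)^2 .
\]
\end{example}

\begin{example}
Suppose that $d=1$ and $r=2$, and that $r_\tau=1$ only for $\tau=\sigma,\sbar$. Then Theorem \ref{thmB} gives
\[
\la\hch_2(H_\sigma)\ra\equiv-\left(\frac1n\frac{\zeta_F'(-1)}{\zeta_F(-1)}+\frac12\right)\deg\omega_\sigma ,
\]
in agreement with Yuan's formula for Shimura curves \cite{Yua22}. Our proof uses that formula only for one curve over $\Q$.
\end{example}

\subsection{Outline of the proofs of the main results}
Colmez regarded his conjecture as a product formula for periods, with one Euler factor coming from each prime. We follow this point of view.
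In Section \ref{lattices} we modify $H_\sigma$ at a prime $p$ by means of the Hodge--Tate map. This makes $\omega_\sigma$ nef modulo $p$, and it changes
$\la\hch_{d+1}(H_\sigma)\ra$ by exactly one Euler term at $s=d+1$. Such modifications of the Hodge bundle are used by Pilloni and Stroh \cite{PS16}, and $p$-adic
Hodge theory is used to define heights in \cite{PST21}.

In Section \ref{slopes} we bound quotients of the Hodge bundle from below by Bost's slope method. After modification at all $p\leq X$, the line bundle
$\OO(1)$ on $\PP(\omega_\sigma)$ is then arithmetically nef up to a constant $O(\log X)$ and $1/X$ times an ample class. If $r_\sbar=1$ and $d\geq2$, its
geometric volume is zero. In Section \ref{vanishing} we deduce that its arithmetic self-intersection tends to zero, which reduces dimension $d$ to dimension $d-1$.

This argument is not available when $d=1$. There we use the arithmetic Hodge index theorem to compare any two curves on a surface. We then place
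a given curve on a common surface with a Shimura curve over $\Q$, for which the answer is known. This is done in Section \ref{proofB}.
Theorem \ref{thmA} is proved in Section \ref{proofA}.

\section{Arithmetic degrees and the functional equation}\label{prelim}

\subsection{Models}
Choose a number field $K\supset E^s$ over which the family is defined. By a \textit{model} we mean a regular integral scheme $\cS$, projective and flat over $\OO_K$, whose
generic fibre is an alteration of $S_K$. By \cite{dJ96}, every alteration of a model is dominated by another model, and we pass to such models freely.
We use the arithmetic Chow rings and characteristic classes of Gillet and Soul\'e \cite{GS90,BGS94}. We define $\la\alpha\ra$ as the arithmetic degree of $\alpha$, divided by $[K:\Q]$ and by
the degree of the alteration. The same normalization is used on projective bundles over $\cS$. The symbol $\deg$ refers to the underlying class on the geometric generic fibre.
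We need two standard facts.

\begin{itemize}
\item[(I1)] Let $V'\subset V$ be hermitian bundles which agree, with their metrics, away from $p$. Then $\hch_j(V)-\hch_j(V')$ is the localized Chern character
$\hch_j(V/V')$. This is a rational cycle supported above $p$, and it is additive in exact sequences of sheaves supported above $p$.
Its product with any class of complementary degree has arithmetic degree in $\Q\log p$.
\item[(I2)] Suppose that $\alpha$ has zero curvature form, and that the class $\gamma$ of complementary degree is represented on $S$ by $\sum a_i[V_i]$ with $a_i\in\Q$. Then
$\la\alpha\gamma\ra\equiv\sum a_i\la\alpha|_{V_i}\ra$. Here and below, subvarieties are replaced by resolutions.
\end{itemize}

\subsection{Hodge bundles}
By Griffiths' curvature formula, $\omega_\sigma$ is semipositive and the Chern forms of $H_\sigma$ vanish in positive degree. With $\sigma$ fixed, we write
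\[
u_j:=\hch_j(H_\sigma)\qquad(j\geq1).
\]
Thus (I2) applies to $u_j$, and for $j\geq1$ we have
\begin{equation}\label{parity}
\ch_j(\omega_\sbar)=(-1)^{j+1}\ch_j(\omega_\sigma)
\end{equation}
as forms. The monodromy of the flat line bundle $\det H_\sigma$ consists of units $\epsilon\in\sigma(E)$ with $\epsilon\overline\epsilon=1$, that is, of roots of unity.
So a power of $\det H_\sigma$ has a trivialization on $S$ whose norm is constant at each complex place. It follows that
\begin{equation}\label{u1}
\la u_1\gamma\ra\equiv0\quad\text{whenever }\deg\gamma=0 .
\end{equation}

\subsection{A reformulation}
For a subvariety $V\subset S$ of dimension $j\geq1$, put
\[
\phi_V(g):=\deg\ch_j(\omega_{g\sigma}|_V),\qquad b(V):=\la u_{j+1}|_V\ra-Z(\phi_V,j+1)\in\R/\cL .
\]
We extend $\phi$ and $b$ linearly to rational cycles. The Euler product converges at $j+1$, and the term of each prime $p$ lies in $\Q\log p$ because $\phi_V$ has rational values. Hence
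\begin{equation}\label{euler}
Z(\phi_V,j+1)\equiv-\sum_p\log p\sum_{k\geq1}p^{-(j+1)k}\phi_V^0(\Frob_p^k),
\end{equation}
where any finite set of primes containing the ramified ones is omitted. Let $\gamma_0$ be Euler's constant, and put
\[
\beta_d:=\frac{\eta_d}2-\gamma_0-\log(2\pi).
\]

\begin{lemma}\label{reform}
Formula \eqref{MRformula} is equivalent to
\begin{equation}\label{goal}
b(S)\equiv\beta_d\deg\ch_d(\omega_\sigma).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{parity}, complex conjugation acts by $(-1)^{d+1}$ in each character $\chi$ occurring in $f_\sigma$. For such $\chi$, with conductor $\mathfrak f_\chi$, the functional equation gives
$L(\chi,-d)\neq0$ and
\[
-\frac{L'(\chi,-d)}{L(\chi,-d)}=\frac{L'(\overline\chi,d+1)}{L(\overline\chi,d+1)}+\log\mathfrak f_\chi+\chi(1)\bigl(\eta_d-\gamma_0-\log(2\pi)\bigr).
\]
Multiply by $(f_\sigma,\chi)=(\phi_S,\overline\chi)$ and sum over $\chi$. The conductors contribute an element of $\cL$, since $f_\sigma$ and the local Artin characters have
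rational values. Finally, $\sum_\chi(f_\sigma,\chi)\chi(1)=\deg\ch_d(\omega_\sigma)$.
\end{proof}

\begin{lemma}\label{operations}
The validity of \eqref{goal} is unaffected by the following operations.
\begin{itemize}
\item[(i)] Pulling back by an alteration of $S$, or replacing $\sigma$ by $\sbar$.
\item[(ii)] Replacing $A$ by an isogenous family, whose polarization is a rational multiple of the transported one.
\item[(iii)] Taking the product of $A$ with a constant polarized abelian variety with complex multiplication by $E$.
\item[(iv)] Replacing $E$ by a CM field $E'\supset E$, the family by $A\otimes_EE'$, and $\sigma$ by an extension to $E'$.
\end{itemize}
\end{lemma}

\begin{proof}
In (i), both sides are multiplied by the degree or by $(-1)^{d+1}$. In (ii), only the lattices at finitely many primes and a rational scale factor in the metric change.
In (iii), one adds constant line bundles, which have $\hch_j=0$ for $j\geq2$ and $\ch_j=0$ for $j\geq1$. In (iv), the family is defined up to isogeny by extending the scalars
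of the skew-hermitian local system $H_1(A,\Q)$. Its eigenbundle at $\tau$ is $\omega_{\tau|_E}$, with the same metric, so $\phi_S$ is merely inflated.
\end{proof}

\subsection{A fixed model}\label{fixed}
In Sections \ref{slopes}--\ref{vanishing} we assume, as Lemma \ref{operations} allows, that $r\geq2$ and that the polarization is principal. Using a toroidal compactification
\cite{FC90}, we fix a model $\cS$ over which $A$ extends to a semi-abelian scheme $\cA$. This extends $\omega$. We extend $\omega_\tau$ as the image of $\omega$, which we may assume to be
locally free.

Call a prime $p$ \textit{good} if $p>r+1$, $p$ is unramified in $E$, and over $\Z_{(p)}$ the scheme $\cS$ is smooth and $\cA$ is an abelian scheme on which $\OO_E\otimes\Z_{(p)}$ acts by
prime-to-$p$ quasi-endomorphisms. All but finitely many primes are good. The others are called \textit{bad}.

\section{A lower bound for the Hodge bundle}\label{slopes}

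Arakelov degrees and slopes over number fields are divided by the degree of the field. We use the following theorem of Bost
(\cite[Section 4]{Bos96a} and \cite[Theorem 4.10]{Bos96b}).

\begin{theorem}[Bost]\label{bost}
Let $N$ be a symmetric ample line bundle on an abelian variety $B/\Qb$. Over a suitable number field there is a smooth semistable model $\mathcal B$ of $B$, and a hermitian
extension $\mathcal N$ of $N$ with translation invariant curvature and degree zero along the origin, such that $H^0(\mathcal B,\mathcal N)$ with its $L^2$-metrics is semistable of slope
\[
-\tfrac12\hF(B)+\tfrac14\log h^0(B,N)+c(\dim B).
\]
\end{theorem}

\begin{proposition}\label{lower}
There is a constant $C$, depending only on the family, such that for every $P\in\cS(\Qb)$, every rank one quotient $\ell$ of $\omega_P$ and every integer $k\geq1$,
\[
\hdeg\ell\geq-\log k-\frac{\hF(A_P)}k-C .
\]
\end{proposition}

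\begin{proof}
Let $N$ be a symmetric line bundle on $A_P$ representing six times the polarization; it is very ample. Apply Theorem \ref{bost} to $N^k$, and let $V$ be the resulting module of
sections. The line $\ell^\vee\subset\Lie A_P$ is tangent to a formal one-parameter subgroup $z\mapsto\exp(ze)$. The bundle $N^k$ separates subschemes of length $k+1$, so restriction
to the subscheme $z^{k+1}=0$ defines a quotient $V'$ of $V$ of rank $k+1$. The determinant of the Taylor coefficients of orders $0,\dots,k$ is a nonzero map of generic fibres
\[
w:\det V'\longrightarrow\ell^{\otimes k(k+1)/2}\otimes(\mathcal N|_0)^{\otimes(k+1)} .
\]
It does not depend on how $N^k$ is trivialized near the origin.

At a finite place $v$, take $e$ to be an integral generator and use an integral trivialization. The $j$-th Taylor coefficient of a section $s$ is $(\partial_e^js)(0)/j!$, where
$\partial_e$ is an integral derivation. Hence $\|w\|_v\leq\prod_{j\leq k}|j!|_v^{-1}$.

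At a complex place, take $e$ to be a unit vector. Sections are entire functions $\theta$ on $\Lie A_P$, with pointwise norm $|\theta(z)|e^{-3\pi kH(z,z)}$, where $H$ is the Riemann form.
Since the base is compact, the injectivity radii of the fibres are bounded below. The mean value inequality and Cauchy's estimate on the unit disc therefore bound each Taylor
coefficient by $e^{C_1k}\|\theta\|_{L^2}$, with $C_1$ independent of $P$, $\ell$ and $k$. By Hadamard's inequality, $\|w\|_v\leq e^{C_1k(k+1)}$.

As $V$ is semistable, the slope of $V'$ is at least that of $V$. The product formula now gives
\[
(k+1)\Bigl(-\tfrac12\hF(A_P)-C_2\Bigr)\leq\frac{k(k+1)}2\,\hdeg\ell+\sum_{j\leq k}\log j!+C_1k(k+1).
\]
Use $\log j!\leq j\log k$ and divide by $k(k+1)/2$.
\end{proof}

\section{Hodge--Tate lattices and Euler factors}\label{lattices}

A \textit{modification at $p$} of a hermitian bundle on $\cS$ is a hermitian bundle on a model dominating $\cS$ which agrees with its pullback away from $p$.
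Put $\delta:=\zeta_p-1$ and $J_\sigma:=\omega_\sbar^\vee$.

\begin{proposition}\label{local}
For every prime $p$ there are modifications $\omega_\sigma^+$ and $J_\sigma^+$ at $p$ such that $\omega_\sigma^+$ is nef on the fibres above $p$.
Write $u_j^+:=\hch_j(\omega_\sigma^+\oplus J_\sigma^+)$. If $p$ is good, they can be chosen so that the following also hold.
\begin{itemize}
\item[(i)] $\delta\omega_\sigma\subset\omega_\sigma^+\subset\omega_\sigma$.
\item[(ii)] If $\nu$ is a cycle supported above $p$ and $j\geq1$, then $\la\nu u_j\gamma\ra=\la\nu u_j^+\gamma\ra=0$ for all $\gamma$.
\item[(iii)] Let $j\geq1$, and let $\gamma$ be a product of $d+1-j$ first Chern classes of hermitian line bundles on $\cS$. Put
$\psi(g):=\deg(\ch_{j-1}(J_{g\sigma})\gamma)$. Then
\[
\la(u_j-u_j^+)\gamma\ra=\log p\sum_{k\geq1}p^{-jk}\psi^0(\Frob_p^k).
\]
\end{itemize}
\end{proposition}

For $j\geq2$ we have $\psi=-\phi_\gamma$, so the right side of (iii) is the term of $p$ in \eqref{euler} for $Z(\phi_\gamma,j)$.
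For $j=1$ it vanishes if $\deg\gamma=0$. The proof of the proposition occupies the rest of this section.

\subsection{Bad primes}
On a model whose generic fibre has a full level $p^3$ structure there is a Hodge--Tate map $\OO^{2rn}\to\omega/p^3$ whose cokernel is killed by $p^2$.
This is due to Fargues \cite[Chapter II]{Far08} over the locus of good reduction, and it extends over the toroidal boundary by \cite[Section 1]{PS16}.
After a blow-up, the inverse image in $\omega$ of the image of this map is locally free. It contains $p^2\omega$, so its reduction modulo $p$ is globally generated.
Let $\omega_\sigma^+$ be its image in $\omega_\sigma$, made locally free by a further blow-up, and let $J_\sigma^+:=J_\sigma$.

\subsection{Dieudonn\'e modules}
From now on $p$ is good. We work above one prime $v\mid p$ of $E^s$ at a time, and write $\sigma':=\Frob_v\circ\sigma$. The polarization identifies $J_\sigma$ with the
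$\sigma$-part of $\Lie\cA^\vee$.

Let $\cS^+$ be the normalization of $\cS$ in an algebraic closure of its function field. Let $R$ be the $v$-adic completion of the ring of functions on the inverse image of an affine
open subset of $\cS$. Then $R$ is a $p$-torsion free perfectoid ring \cite[Section 3]{BIM19}. Let $\varphi$ be the Frobenius of its tilt $R^\flat$. Put
\[
\varepsilon:=(1,\zeta_p,\zeta_{p^2},\dots)\in R^\flat,\qquad t:=\varepsilon^{1/p}-1,\qquad\varpi:=t^{p-1}.
\]
Then $t$ is a nonzerodivisor, $R^\flat/\varpi=R/p$, and $t$ maps to $\delta$.

By Lau's theorem \cite[Theorem 9.8]{Lau18}, $p$-divisible groups over $R$ are anti-equivalent to minuscule Breuil--Kisin--Fargues modules. The equivalence is compatible with
change of perfectoid ring and with the filtered Dieudonn\'e crystal. Reducing modulo $p$, we attach to a $p$-divisible group $G$ a finite projective $R^\flat$-module $\fM(G)$ with maps
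\[
\mathsf F:\varphi^*\fM(G)\to\fM(G),\qquad\mathsf V:\fM(G)\to\varphi^*\fM(G).
\]
Both composites equal $\varpi$, and $\coker\mathsf F=\omega_G/p$ and $\coker\mathsf V=\Lie(G^\vee)/p$.

Let $\fM:=\fM(\cA[p^\infty])$. The action of $\OO_E/p$ splits it into summands $\fM_\sigma$, and $\mathsf V$ maps $\fM_{\sigma'}$ to $\varphi^*\fM_\sigma$ with cokernel $J_{\sigma'}/p$.
The relation $\mathsf F\mathsf V=\varpi$ gives exact sequences
\begin{equation}\label{HT}
0\longrightarrow J_\sigma/p\longrightarrow\fM_\sigma/\varpi\longrightarrow\omega_\sigma/p\longrightarrow0 .
\end{equation}

The morphism $\Q_p/\Z_p\to\mu_{p^\infty}$ defined by $\varepsilon$ is not divisible by $p$. Over the completion of $\Z_p[\zeta_{p^\infty}]$, whose tilt is a valuation ring, it therefore
induces a nonzero map from $\fM(\mu_{p^\infty})$ to the trivial module. The image $t'$ of a generator satisfies $t'^p=(\text{unit})\cdot\varpi t'$, so $t'/t$ is a unit. Hence
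$\fM(\mu_{p^\infty})$ has a generator $e$ with image $t$, and $\mathsf V(e)=1\otimes e$.

The Tate modules of $\cA$ and $\cA^\vee$ are constant over $\cS^+$. The group $T_p\cA^\vee=\Hom(\cA[p^\infty],\mu_{p^\infty})$ is free of rank $r$ over $\OO_E\otimes\Z_p$, and we fix a basis.
Pulling back $e$ gives maps
\[
\alpha_\sigma:(R^\flat)^r\longrightarrow\fM_\sigma\qquad\text{with}\qquad\mathsf V\circ\alpha_{\sigma'}=\varphi^*\alpha_\sigma .
\]
Elements of $T_p\cA=\Hom(\Q_p/\Z_p,\cA[p^\infty])$ give maps in the opposite direction, and the composite is $t$ times the Weil pairing, which is perfect. Thus $t$ kills $\coker\alpha_\sigma$ and
$\det\alpha_\sigma$ divides $t^r$. Pulling back the displayed relation by $\varphi^{-1}$, we obtain a factorization
\begin{equation}\label{factor}
\alpha_\sigma=\mathsf V'\circ\alpha',\qquad\varphi^*\alpha'=\alpha_{\sigma'},\qquad\varphi^*(\coker\mathsf V')=J_{\sigma'}/p .
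\end{equation}

Now reduce all these modules and maps modulo $\varpi$. They glue to vector bundles and maps on $\cS^+/p$. Being of finite presentation, they descend, with the properties above,
to the reduction modulo $p$ of a model. We keep the same notation there, with $\varphi$ replaced by the absolute Frobenius $\Fr$. The sheaf $\cQ:=\coker\mathsf V'$ is locally free on the divisor cut
out by the constant $(\zeta_{p^2}-1)^{p-1}$, which has valuation $1/p$.

We shall lift these maps locally to characteristic zero, always near the fibre above $v$. Since $r<p-1$, the determinant of any lift of $\alpha_\sigma$, $\alpha'$ or $\mathsf V'$ divides $\delta^r$.
So the lift is injective and has the same cokernel as the original map. In particular, \eqref{factor} gives an exact sequence
\begin{equation}\label{cokernels}
0\longrightarrow\coker\alpha'\longrightarrow\coker\alpha_\sigma\longrightarrow\cQ\longrightarrow0 .
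\end{equation}

\subsection{Proof of Proposition \ref{local} (i) and (ii)}
Locally, split \eqref{HT} and lift $\alpha_\sigma$ to a map $\widetilde\alpha:\OO^r\to J_\sigma\oplus\omega_\sigma$. Its image contains $\delta(J_\sigma\oplus\omega_\sigma)$.
Let $\omega_\sigma^+$ be the projection of the image to $\omega_\sigma$, and let $J_\sigma^+$ be the intersection of the image with $J_\sigma$. These subsheaves contain $\delta\omega_\sigma$ and
$\delta J_\sigma$, and are determined by the data modulo $p$. So they glue, and there is an exact sequence
\begin{equation}\label{ext}
0\longrightarrow J_\sigma/J_\sigma^+\longrightarrow\coker\alpha_\sigma\longrightarrow\omega_\sigma/\omega_\sigma^+\longrightarrow0 .
\end{equation}
We carry out this construction on a model on which the ideal of maximal minors of $\OO^r\to\omega_\sigma$ is invertible. Then $\omega_\sigma^+$ is locally free, and hence so is $J_\sigma^+$. This gives (i).

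Changing the local choices changes $\widetilde\alpha$ by a multiple of $p$, hence by a map into $\delta$ times its image. Thus the local sequences
$0\to J_\sigma^+\to\OO^r\to\omega_\sigma^+\to0$ glue modulo $\delta$. On the reduced fibre, therefore, $\omega_\sigma^+$ is globally generated and $\omega_\sigma^+\oplus J_\sigma^+$ has trivial
Chern classes. This proves the nefness, and (ii) for $u_j^+$. The classes $\ch_j(H_\sigma)$ vanish in the cohomology of the generic fibre of $\cS$, and so in the $\ell$-adic cohomology of its smooth
fibres above $p$. By the projection formula, this proves (ii) for $u_j$. \qed

\subsection{Proof of Proposition \ref{local} (iii)}
For a coherent sheaf $\mathcal F$ supported above $v$, put $[\mathcal F]:=\la\hch_j(\mathcal F)\gamma\ra$. Let $y_\sigma:=[\coker\alpha_\sigma]$.
By \eqref{ext} and (I1), $y_\sigma$ is the contribution of $v$ to $\la(u_j-u_j^+)\gamma\ra$. We compute the two outer terms of \eqref{cokernels}.

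Let $I_i$ be the ideal generated by the $i\times i$ minors of the first $i$ columns of a local lift of $\alpha'$. It contains $\delta^r$, so it is independent of the lift.
After changing the model we may write $I_i=\OO(-D_i)$ with vertical divisors $D_i$, where $D_0=0$. The saturation of the span of the first $i$ columns is then a subbundle with determinant
$\OO(D_i)$. Hence $\coker\alpha'$ has a filtration with quotients $\OO(D_i-D_{i-1})/\OO$, and
\[
[\coker\alpha']=\frac1{j!}\sum_{i=1}^r\la(D_i-D_{i-1})^j\gamma\ra .
\]
The minors of $\alpha_{\sigma'}=\Fr^*\alpha'$ are congruent modulo $p$ to the $p$-th powers of those of $\alpha'$, and the ideals they generate again contain $\delta^r$. By Nakayama's lemma these ideals are
$\OO(-pD_i)$. The same formula, applied to $\alpha_{\sigma'}$, gives
\[
y_{\sigma'}=p^j\,[\coker\alpha'].
\]

The sheaf $\cQ$ is a vector bundle on a divisor with trivial normal bundle, equal to $1/p$ times the part of $\operatorname{div}(p)$ above $v$. On the reduced fibre we have $\Fr^*\cQ=J_{\sigma'}$, and $\Fr^*$ multiplies
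$\ch_{j-1}$ by $p^{j-1}$. Put $w_v:=[E^s_v:\Q_p]/[E^s:\Q]$. Riemann--Roch for this divisor and the constancy of degrees in flat families give
\[
[\cQ]=w_v\log p\cdot p^{-j}\deg(\ch_{j-1}(J_{\sigma'})\gamma).
\]

Substituting in \eqref{cokernels}, we find for every $\sigma$ that
\[
y_\sigma=p^{-j}\Bigl(y_{\sigma'}+w_v\log p\cdot\deg(\ch_{j-1}(J_{\sigma'})\gamma)\Bigr).
\]
Iteration yields $y_\sigma=w_v\log p\sum_{k\geq1}p^{-jk}\psi(\Frob_v^k)$. Summing over $v\mid p$ replaces $\psi$ by $\psi^0$. \qed

\section{Two vanishing results}\label{vanishing}

Assume from now on that $r_\sbar=1$ and $m:=r_\sigma\geq1$. Write $W:=\omega_\sigma$ and $x:=\widehat c_1(\omega_\sbar)$. Let $Y=\PP(W)$ be the bundle of rank one quotients over $S$.
It has dimension $N=d+m-1$, and we let $\xi$ be the first Chern class of $\OO(1)$. On the generic fibre, the direct image of $\xi^{m-1+i}$ is the part of degree $i$ of $c(W^\vee)^{-1}=1+x$. Therefore
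\begin{equation}\label{segrezero}
\deg\xi^N=0\quad\text{if }d\geq2 .
\end{equation}

Let $X$ be an integer larger than all bad primes. Let $W_X$ be obtained from $W$ by making the modifications of Proposition \ref{local} at all $p\leq X$, on a common model.
Let $\xi_X$ be the arithmetic first Chern class of $\OO(1)$ on $\PP(W_X)$.

Fix an arithmetically ample hermitian line bundle $L$ on $\cS$. We take it so large that $\hF(A_P)\leq h_L(P)$ for all $P$, and that $H^1_{\mathrm{dR}}(\cA)\otimes L$ is globally generated away from
the bad primes. A real number $c$ will also denote the trivial line bundle with the constant metric of height $c$.

A hermitian $\Q$-line bundle is \textit{nef} if its curvature is semipositive and its degree on every horizontal or vertical curve is nonnegative. We use the following results for nef bundles on a model of $Y$.

\begin{itemize}
\item[(N1)] Intersection numbers of nef bundles are nonnegative. If $D$ is nef and generically ample, then $\la D^{N+1}\ra\leq(N+1)\,e(D)\deg D^N$, where $e(D)$ is the essential minimum
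of the height $h_D$ (Zhang \cite{Zha95a,Zha95b}).
\item[(N2)] If $D$ is nef and generically ample, and $\deg(D^{N-1}M)=0$, then $\la D^{N-1}M^2\ra\leq0$ (the arithmetic Hodge index theorem; Moriwaki \cite{Mor96}, Yuan--Zhang \cite{YZ17}).
\end{itemize}
Both statements remain valid when the generic fibre of $D$ is the pullback of an ample bundle by an alteration, as one sees by adding a small ample class.

\begin{lemma}\label{nef}
There is a constant $C$ such that $D_X:=\xi_X+X^{-1}L+C\log X$ is nef for all $X$. Moreover:
\begin{itemize}
\item[(i)] for fixed hermitian line bundles $M_1,\dots,M_i$ on $\cS$, we have $\la D_X^{N+1-i}M_1\cdots M_i\ra=O(\log X)$;
\item[(ii)] if $d\geq2$, then $\la D_X^{N+1}\ra=O(X^{-1}\log X)$.
\end{itemize}
\end{lemma}

\begin{proof}
The curvature is semipositive. On the fibres above $p\leq X$, the class $\xi_X$ is nef by Proposition \ref{local}. Above $p>X$, the Verschiebung exhibits $\Fr^*\omega$ as a quotient of $H^1_{\mathrm{dR}}$.
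So $p\xi_X+L$ is nef there, and hence so is $\xi_X+X^{-1}L$. By Proposition \ref{local} (i),
\begin{equation}\label{heights}
|h_{\xi_X}-h_\xi|\leq\sum_{p\leq X}\frac{\log p}{p-1}+O(1)=O(\log X).
\end{equation}
A point of $Y$ over $P$ is a quotient line $\ell$ of $\omega_P$, and its $\xi$-height is $\hdeg\ell$. Proposition \ref{lower} with $k=X$ now shows that $h_{D_X}\geq0$ if $C$ is large.

There is a Zariski dense set of points on which any given finite collection of height functions is bounded: take the inverse images of torsion points under a finite map to $\PP^N$.
By \eqref{heights}, $e(D_X)=O(\log X)$. Since $W$ is nef on the generic fibre, $\xi+X^{-1}L$ is ample there. If $d\geq2$, its degree is $O(X^{-1})$ by \eqref{segrezero}. So (N1) gives (ii).

For (i) we may assume by linearity that the $M_a$ are arithmetically ample. By (N1), the number in question lies between $0$ and $\la(D_X+\sum M_a)^{N+1}\ra$, and the latter is $O(\log X)$ by the same argument.
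\end{proof}

\begin{proposition}\label{limits}
The following statements hold as $X\to\infty$.
\begin{itemize}
\item[(i)] If $d\geq2$, then $\la\xi_X^{N+1}\ra\to0$.
\item[(ii)] Let $d=2$, and suppose that $x$ is not numerically trivial on $S$. If $M$ is a hermitian line bundle on $\cS$ with $\deg(xM)=0$, then $\la\xi_X^NM\ra\to0$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $D=D_X$, and expand $\xi_X=D-X^{-1}L-C\log X$. The constant contributes a multiple of $\deg\xi^N=0$ in (i), and a multiple of $\deg(\xi^{N-1}M)=\deg(xM)=0$ in (ii). By Lemma \ref{nef} (i), the terms
involving $L$ are $O(X^{-1}\log X)$. So (i) follows from Lemma \ref{nef} (ii), and for (ii) it remains to prove that $\la D^NM\ra\to0$.

Put $B(M',M''):=\la D^{N-1}M'M''\ra$ and $\mu(M'):=\deg(D^{N-1}M')$. Since $x$ is nef and not numerically trivial, $\mu(L)\geq\deg(xL)>0$. On the other hand $\mu(D)$ and $\mu(M)$ are $O(X^{-1})$.
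Hence there are rational numbers $a,a'=O(X^{-1})$ such that $D':=D-aL$ and $M':=M-a'L$ lie in the kernel of $\mu$. By Lemma \ref{nef},
\[
B(D',D')=O\Bigl(\frac{\log X}X\Bigr),\qquad B(M',M')=O(\log X),\qquad B(D',M')=\la D^NM\ra+O\Bigl(\frac{\log X}X\Bigr).
\]
By (N2), $B$ is negative semidefinite on the kernel of $\mu$. The Cauchy--Schwarz inequality gives $\la D^NM\ra=O(X^{-1/2}\log X)$.
\end{proof}

\section{Proof of Theorem \ref{thmB}}\label{proofB}

By Lemma \ref{operations} we may interchange $\sigma$ and $\sbar$ and add constant factors. So we assume that $r_\sbar=1$ and $m=r_\sigma\geq1$, and keep the notation of Section \ref{vanishing}.
As forms, $c(W)=(1-x)^{-1}$ and $j!\ch_j(W)=(-1)^{j+1}x^j$ for $j\geq1$. By Lemma \ref{reform}, we must prove that
\begin{equation}\label{goal2}
d!\,b(S)\equiv(-1)^{d+1}\beta_d\deg x^d .
\end{equation}

\subsection{Segre classes}
Let $\sum_i\widehat s_i:=\widehat c(W^\vee)^{-1}$. Newton's identities give
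\[
\sum_i\widehat s_i=(1+x)\exp\Bigl(\sum_{j\geq1}(j-1)!\,u_j\Bigr).
\]
For $i\geq2$ we therefore have
\begin{equation}\label{segre}
\widehat s_i=(i-1)!\,u_i+(i-2)!\,xu_{i-1}+T_i ,
\end{equation}
where $T_i$ is a rational combination of monomials in $x,u_1,\dots,u_{i-1}$, each with at least two factors $u_j$.

The direct image of the arithmetic class $\xi^{m-1+i}$ differs from $\widehat s_i$ by the class of a form of degree $(i-1,i-1)$ which is a universal polynomial in the Chern forms of $W$ \cite{Mou04}.
Since $c(W)=(1-x)^{-1}$, there are constants $\rho_{i,m}$, depending only on $i$ and $m$, such that
\begin{equation}\label{secondary}
\la\xi^{m-1+i}\gamma\ra=\la\widehat s_i\gamma\ra+\rho_{i,m}\deg(x^{i-1}\gamma).
\end{equation}
Both \eqref{segre} and \eqref{secondary} also hold for the modified bundles.

\begin{lemma}\label{rho}
If $2\leq d\leq m$, then $\rho_{d+1,m}=(-1)^d/(2d)$.
\end{lemma}

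\begin{proof}
On $\PP^d_\Z\subset\PP^m_\Z$, consider $0\to\OO(-1)\to\OO^{m+1}\to Q\to0$ with the standard metrics. Here $c(Q)=(1-x)^{-1}$ as forms, with $x=\widehat c_1(\OO(1))$. So \eqref{segre} and
\eqref{secondary} apply to $W=Q$, with $u_j=\hch_j(Q\oplus\OO(-1))$. By the computation of the Bott--Chern forms of this sequence \cite{GS90,Tam97}, $u_1=0$, and for $j\geq2$ the class $u_j$ is that of the closed form
$\eta_{j-1}\ch_{j-1}(Q)$. Products of two such classes vanish, and the arithmetic degree of a form is half its integral. Thus
\[
\la\widehat s_{d+1}\ra=\tfrac12(-1)^{d+1}(\eta_d-\eta_{d-1})=\frac{(-1)^{d+1}}{2d}.
\]
The class $\xi$ is pulled back from $\PP(\OO^{m+1})$ over $\Z$, which has dimension $m+1<m+d$. Hence $\xi^{m+d}=0$, and \eqref{secondary} gives the result.
\end{proof}

We record how the terms of \eqref{segre} change under the modification at a good prime $p$. By (I1), the differences $x-x^+$ and $u_j-u_j^+$ are supported above $p$. Replacing the factors of a monomial one at a time and using
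Proposition \ref{local} (ii), we see that $\la T_i\gamma\ra$ does not change, and that $\la(x-x^+)u_{i-1}^+\gamma\ra=0$. So $\la\widehat s_i\gamma\ra$ decreases by
\begin{equation}\label{change}
(i-1)!\,\la(u_i-u_i^+)\gamma\ra+(i-2)!\,\la(u_{i-1}-u_{i-1}^+)x\gamma\ra .
\end{equation}
The changes at different primes add. Those at the bad primes amount to an element of $\cL$ which is independent of $X$.

\subsection{Curves on a surface}

\begin{proposition}\label{surface}
Let $d=2$, and suppose that $x$ is not numerically trivial on $S$. If $z$ is a divisor on $S$ with $\deg(xz)=0$, then $b(z)\equiv0$.
\end{proposition}

\begin{proof}
Choose the model in Section \ref{fixed} so that $\OO(z)$ extends to a hermitian line bundle $M$. Apply \eqref{segre}, \eqref{secondary} and \eqref{change} with $i=2$ and $\gamma=M$.
The term involving $\rho_{2,m}$ vanishes. By \eqref{u1}, $\la\widehat s_2M\ra\equiv\la u_2M\ra$. The second term of \eqref{change} is zero by Proposition \ref{local} (iii) with $j=1$.
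The first term is the Euler term of $Z(\phi_z,2)$ at $p$. By Proposition \ref{limits} (ii), \eqref{euler} and (I2),
\[
0=\lim_{X\to\infty}\la\xi_X^NM\ra\equiv\la u_2M\ra-Z(\phi_z,2)\equiv b(z).\qedhere
\]
\end{proof}

\subsection{The case $d=1$}
We first recall one example. Let $C_0$ be a Shimura curve over $\Qb$, with level structure, for the quaternion algebra of discriminant $6$ over $\Q$. Let $A_0\to C_0$ be the universal abelian surface.
The algebra contains $\Q(i)$. With the polarization whose Rosati involution is $a\mapsto i^{-1}\overline ai$, the scheme $A_0$ is a $\Q(i)$-family of signature $(1,1)$.
Put $\lambda:=\widehat c_1(\omega)$. Up to a rational factor, our metric on $\det\omega$ is $\|\alpha\|^2=(2\pi)^{-2}|\int\alpha\wedge\overline\alpha|$. The formula of Kudla, Rapoport and Yang
\cite{KRY06} (see also \cite{Yua22}) implies that
\[
\la\lambda^2\ra\equiv-\Bigl(2\frac{\zeta'(-1)}{\zeta(-1)}+1\Bigr)\deg\lambda .
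\]
Here $u_2=(\lambda^2+u_1^2)/4$, we have $\la u_1^2\ra\equiv0$ by \eqref{u1}, and $f_\sigma$ is the constant $\deg x=\frac12\deg\lambda>0$. So this is \eqref{MRformula}. By Lemma \ref{reform},
\begin{equation}\label{test}
b(C_0)\equiv\beta_1\deg(x|_{C_0}).
\end{equation}

Now let $A\to C$ be an arbitrary $E$-family over a curve with $r_\sbar=1$. We shall place $C$ and $C_0$ on a common surface. By Lemma \ref{operations} (iv), we may assume that $i\in E$, and replace $A_0$ by
$A_0\otimes_{\Q(i)}E$. This family has signature $(1,1)$ at every embedding.

Add $r+2$ constant CM factors to $A$ and $2r$ to $A_0$, all with CM types containing $\sigma$. At the other pairs of embeddings the types can be chosen freely, and we arrange that both families have signature
$(r+1,r+1)$ there. At $\sigma$ both have signature $(2r+1,1)$. Fix $\Qb\subset\mathbb C$. The rational homology of a fibre of either family is a skew-hermitian space over $E$. The two spaces have the same rank and signatures, so
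the ratio of their determinants is a totally positive element of $F$. We rescale the polarization of one constant factor to make the determinants agree modulo norms. By Landherr's theorem the spaces are then isometric.

After finite covers and isogenies, both families are therefore pulled back from the universal family over one connected unitary Shimura variety $\mathrm{Sh}$ of neat level, defined over $\Qb$.
If $C$ maps to a point, the family is constant and both sides of \eqref{goal2} vanish. So suppose that the images of $C$ and $C_0$ are curves. They are complete, and hence disjoint from the boundary of the
Baily--Borel compactification.

At a boundary component each signature $(a,a')$ drops at least to $(a-1,a'-1)$. So the boundary, if nonempty, has codimension at least $2r+1\geq3$. Intersect the compactification with $\dim\mathrm{Sh}-2$ general
hypersurfaces of large degree containing the two curves. By Bertini's theorem we obtain an irreducible projective surface which contains both curves and misses the boundary.

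Let $S$ be a resolution of this surface, and let $C',C_0'\subset S$ be curves dominating the images of $C,C_0$. The $E$-family over $S$ has $r_\sbar=1$, and $\deg(xC_0')>0$. Proposition \ref{surface}, applied to
\[
z:=\deg(xC_0')\,C'-\deg(xC')\,C_0' ,
\]
gives $\deg(xC_0')\,b(C')\equiv\deg(xC')\,b(C_0')$. Both $b$ and $\deg x$ are multiplied by the degree under a finite cover of curves. So \eqref{test} implies that $b(C)\equiv\beta_1\deg(x|_C)$, which is \eqref{goal2} for $d=1$.

\subsection{The case $d\geq2$}
Suppose that the theorem is known in dimensions $1,\dots,d-1$. We first show that $\la T_{d+1}\ra\equiv0$. Each of its monomials has the form $u_j\gamma$, where $j\leq d$ and $\gamma$ is numerically trivial on $S$.
If $j=1$, we use \eqref{u1}. If $j\geq2$, then $\phi_\gamma=0$, and (I2) and the induction hypothesis give
\[
\la u_j\gamma\ra\equiv Z(\phi_\gamma,j)+\beta_{j-1}\phi_\gamma(1)=0 .
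\]

Let $z$ be a divisor on $S$ in the class $x$. Apply \eqref{segre}, \eqref{secondary} and \eqref{change} with $i=d+1$ and $\gamma=1$. By Proposition \ref{local} (iii), the two terms of \eqref{change} are the Euler terms at $p$ of
$d!\,Z(\phi_S,d+1)$ and $(d-1)!\,Z(\phi_z,d)$. Both series converge, since $d\geq2$. Proposition \ref{limits} (i) therefore gives
\[
0=\lim_{X\to\infty}\la\xi_X^{N+1}\ra\equiv d!\,b(S)+(d-1)!\,b(z)+\rho_{d+1,m}\deg x^d .
\]
By induction, $(d-1)!\,b(z)\equiv(-1)^d\beta_{d-1}\deg x^d$. If $d>m$, then $\deg x^d=\deg c_d(W)=0$ and \eqref{goal2} follows. If $d\leq m$, Lemma \ref{rho} gives
\[
d!\,b(S)\equiv(-1)^{d+1}\Bigl(\beta_{d-1}+\frac1{2d}\Bigr)\deg x^d=(-1)^{d+1}\beta_d\deg x^d .
\]
This is \eqref{goal2}, and Theorem \ref{thmB} is proved. \qed

\section{Proof of Theorem \ref{thmA}}\label{proofA}

We adapt the ray class construction of \cite[Section 7]{BM16}. Let $\mathcal T$ consist of $\mathcal U_1\cup\mathcal U_2$ and the primes above $2$ which are not in $\mathcal R$.
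By weak approximation there is a totally negative $a\in F^\times$ which is a unit at the primes in $\mathcal T$, is a local square at those outside $\mathcal U_2$, and whose square root generates the unramified quadratic extension at those in
$\mathcal U_2$. Let $\mathfrak m$ be the product of the real places and of powers of the primes in $\mathcal T$, taken so high that elements congruent to $1$ modulo $\mathfrak m$ are local squares at these primes.

The primes $\fq$ in the ray class of $a\prod_{\mathfrak r\in\mathcal R}\mathfrak r^{-1}$ modulo $\mathfrak m$ have positive natural density. Let $q$ be the rational prime below $\fq$. We discard those $\fq$ which have residue degree greater
than one, and those for which $q$ divides $2d_F$ or lies below a prime in $\mathcal R\cup\mathcal T$. This does not change the density. For each remaining $\fq$ we have
\[
\fq\prod_{\mathfrak r\in\mathcal R}\mathfrak r=aa_\fq\OO_F
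\]
with $a_\fq$ congruent to $1$ modulo $\mathfrak m$. Put $\Delta_\fq:=aa_\fq$. It is totally negative, and it has the same square class as $a$ at each prime in $\mathcal T$. Hence $E:=E_\fq$ is a CM field satisfying (ii).

The prime $q$ is unramified in $F$, we have $F_\fq=\Q_q$, and $\fq$ is the only prime above $q$ which ramifies in $E$. So an inertia group at $q$ acts on $\Hom(E,\Qb)$ through a single transposition
$(\tau\ \overline\tau)$. Conjugating, we find that $\Gal(E^s/\Q)$ contains all $n$ such transpositions. Since $n\geq2$, they have fixed points, and $E/\Q$ is not Galois. This proves (i).

The transpositions generate a group which permutes the CM types transitively. By \cite[Proposition 5.1]{BM16}, transitivity and the averaged formula \cite{AGHM18,YZ18} imply the Colmez conjecture in the form \eqref{colmez}.
This proves (iii).

The first assertion of (iv) is a case of Theorem \ref{thmB}. Now let $d$ be even, and put $c_\tau:=\deg\ch_d(\omega_\tau)$. By \eqref{parity}, $c_{\overline\tau}=-c_\tau$. We have $f_\sigma=\sum_\tau c_\tau\mathbf 1_\tau$, where
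$\mathbf 1_\tau$ is the characteristic function of $\{g: g\tau=\sigma\}$. If $\tau\neq\sigma,\sbar$, conjugation by $(\tau\ \overline\tau)$ interchanges $\mathbf 1_\tau$ and $\mathbf 1_{\overline\tau}$. So these terms cancel in $f_\sigma^0$, and
\[
f_\sigma^0=c_\sigma(\mathbf 1_\sigma-\mathbf 1_\sbar)^0=\frac{c_\sigma}n\operatorname{Ind}_F^{\Q}\chi_{E/F}.
\]
Substituting this in \eqref{MRformula} gives \eqref{nice}. \qed

\end{document}
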